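\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,a4wide}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\e}[1]{\mathrm e^{#1}}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\fa}{\mathfrak a}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\diam}{diam}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[A proof of Langer's formula]{Singularity analysis for interacting droplets:\\ a proof of Langer's formula}
\author{Claude}
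\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Langer predicted in 1967 that the pressure of a short-range system continues analytically around a first-order transition point, and that the jump across the resulting cut is given by the critical droplet. We prove this, with the exact prefactor, for low-temperature polygonal Markov fields, the isotropic continuum analogues of the planar Ising model. The infinite-volume pressure extends to a sector of opening larger than $2\pi$ in the magnetic field. At field $-h$ its imaginary part is asymptotic to $\pm\frac{\Delta}{4\pi}\exp(-\pi\tau^2/\Delta)$, where $\tau$ is the surface tension and $\Delta=2m^*h$. As an application, the divergent Taylor series of the pressure is Borel summable and its coefficients are determined up to a factor $1+o(1)$. The proof combines complex dilations, a complex cutoff on the droplet area, and a renewal structure for interfaces.
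\end{abstract}

\section{Introduction}

Stretched exponential weights $\exp(-k^\alpha)$ are the simplest model of condensation: a droplet of volume $k$ pays for its surface. Ercolani, Jansen and Ueltschi~\cite{EJU} developed a singularity analysis for such weights. The generating function extends to a slit plane, its imaginary part on the slit is a contour integral over complex droplet sizes, and a saddle point evaluates this integral. Their theory rests on two hypotheses. The droplets are independent, and their weights are values of a given analytic function.

In a real system neither hypothesis is available. Droplets exclude each other, contain smaller droplets, and have fluctuating boundaries. Following Andreev~\cite{An}, and in parallel with Fisher~\cite{Fi}, Langer~\cite{La} argued that the analytic picture survives all of this. The pressure should continue \emph{around} the transition point, and on the metastable side it should acquire an exponentially small imaginary part, determined by the critical droplet. This prediction underlies the theories of nucleation and of false vacuum decay~\cite{CC}. For isotropic systems in the plane it takes a very precise form, due to G\"unther, Nicole and Wallace~\cite{GNW} for the power and to Kiselev and Selivanov~\cite{KS} and Voloshin~\cite{Vo} for the constant:
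\be\label{eq:langer}
 |\Im p|\sim\frac{\Delta}{4\pi}\exp\Bigl(-\frac{\pi\tau^2}{\Delta}\Bigr)\qquad(\Delta\searrow0).
\ee
Here $\tau$ is the surface tension and $\Delta$ is the pressure difference between the phases. No other feature of the model is supposed to enter.

We prove the existence of the continuation and formula~\eqref{eq:langer} for the polygonal Markov fields of Arak and Surgailis~\cite{AS}. These are two-colourings of the plane with a spatial Markov property, in which interfaces cost their length. At low temperature they have a spontaneous magnetization~\cite{Ni} and obey the Wulff construction~\cite{Sc}. Our results hold in infinite volume and at every fixed, sufficiently low temperature.

The closest rigorous results are those of Isakov~\cite{Is} and of Friedli and Pfister~\cite{FP}. They show for low-temperature lattice models that the pressure has no analytic continuation \emph{through} the transition point. They do not decide whether one can go around it. Evidence for Langer's picture comes from semiclassical calculations~\cite{MR} and from numerical work on the Ising field theory~\cite{FZ}. Its counterpart for quantum systems with finitely many degrees of freedom is a theorem~\cite{HS}. We know of no published proof of~\eqref{eq:langer} for a short-range system with fluctuating interfaces.

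Several tools are borrowed. Analytic continuation by scaling is Symanzik's argument for the anharmonic oscillator, see~\cite{Si}. The stability of contours is proven as in Pirogov--Sinai theory~\cite{Za,BI}. The renewal structure uses Nummelin's splitting~\cite{Nu}. The computation of the prefactor rests on L\'evy's area formula and on the analogy, familiar to physicists, between an interface and a charged particle in a constant field. Our intermediate Theorem~\ref{thm:drop} is a relative of the sharp fixed-area asymptotics of Hryniv and Ioffe~\cite{HI} for lattice polygons. The main new device is a cutoff on the droplet area that takes complex values. It yields an exact contour integral for the jump of the pressure, in the presence of all interactions.

Section~\ref{sec:results} contains the model and the theorems, and Section~\ref{sec:strategy} outlines the proof in five steps. Steps~1 and~2 are prepared in Section~\ref{sec:cont}. Steps~3 and~4 concern large contours at coexistence and occupy Section~\ref{sec:drop} and the appendix. The contour integral is evaluated in Section~\ref{sec:eval}.

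\section{Results}\label{sec:results}

\subsection{Preliminaries}

A \emph{contour} is a simple closed polygon $\gamma\subset\R^2$. It has length $|\gamma|$, interior $\Int\gamma$ of area $A(\gamma)$, and $n(\gamma)$ vertices. Fix $\lambda>0$ and an even measurable function $v:(-\pi,\pi)\to[\frac12,1]$, and put $\omega(\theta)=\lambda v(\theta)|\sin\theta|$. On contours with vertices $x_1,\dots,x_n$, edge lengths $\ell_i$ and turning angles $\theta_i$, let
\be\label{eq:Theta}
 \Theta(\dd\gamma)=\frac1{2n}\prod_{i=1}^n\frac{\omega(\theta_i)}{\ell_i}\,\dd x_i\qquad(n\ge3).
\ee
A subscript $0$ on a translation invariant measure, as in $\Theta_0$, denotes the measure per unit area on translation classes. Given disjoint contours, set $\sigma(x)=+1$ or $-1$ according as an even or an odd number of them surround $x$. The partition function in a bounded open set $\Lambda$, with plus boundary condition and field $h$, is
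\be\label{eq:Z}
 Z_\Lambda(h)=\sum_{k\ge0}\frac1{k!}\int_{\gamma_1,\dots,\gamma_k\subset\Lambda\text{ disjoint}}\exp\Bigl(h\int_\Lambda\sigma\Bigr)\prod_{i=1}^k\e{-|\gamma_i|}\,\Theta(\dd\gamma_i).
\ee
For $v=1$, the measure~\eqref{eq:Theta} assigns to each edge $\lambda$ times the invariant measure on lines. Then~\eqref{eq:Z} is the length-interacting Arak--Surgailis field; in the notation of~\cite{Sc}, $\lambda=1/(2+\beta)$ after a change of the unit of length. Thus small $\lambda$ means low temperature. A general $v$ adds an energy for each corner.

For small $h\ge0$ the pressure is $p(h)=\lim|\Lambda|^{-1}\log Z_\Lambda(h)$, along squares. The spontaneous magnetization is $m^*=p'(0+)$. Let $N(A)$ be the expected number of contours with $A(\gamma)\ge A$, per unit area, in the infinite-volume plus state at $h=0$. For small $\lambda$ all these limits exist and $m^*$ is close to $1$, see Section~\ref{sec:cont}. By symmetry the minus state has magnetization $-m^*$, so $h=0$ is a first-order transition point.

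The heuristics behind~\eqref{eq:langer} are as follows. At field $-h$, a droplet of the minus phase of area $A$ costs $\tau\sqrt{4\pi A}$ and gains $\Delta A$, where $\Delta=2m^*h$. The net cost is largest for a disc of radius $R$ and area $A_c$, where it equals $S$:
\be\label{eq:crit}
 R=\frac\tau\Delta,\qquad A_c=\pi R^2,\qquad S=\frac{\pi\tau^2}\Delta=\Delta A_c=\pi\tau R.
\ee
The integral over droplet areas diverges beyond $A_c$. Turning it into the imaginary direction at $A_c$ produces an imaginary part of exponential order $\e{-S}$.

\subsection{Main theorems}

\begin{theorem}\label{thm:cont}
Let $\pi<\vartheta<3\pi/2$ and let $\lambda$ be sufficiently small, depending on $\vartheta$. For some $h_0>0$, the pressure extends to a holomorphic function on the sector
$$\{0<|h|<h_0,\ |\arg h|<\vartheta\}$$
of the Riemann surface of the logarithm. There are real numbers $p_k$ and a constant $C$ such that, throughout the sector and for all $n\ge1$,
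$$\Bigl|p(h)-\sum_{k<n}p_kh^k\Bigr|\le C^n\,n!\,|h|^n .$$
\end{theorem}

The next theorem defines the surface tension, as the cost per unit length of a large contour at coexistence.

\begin{theorem}\label{thm:drop}
For sufficiently small $\lambda$ there is $\tau>0$ such that
$$N(A)\sim\sqrt{\frac\tau{2\pi}}\,(4\pi A)^{-3/4}\,\e{-\tau\sqrt{4\pi A}}\qquad(A\to\infty).$$
\end{theorem}

\begin{theorem}[Langer's formula]\label{thm:langer}
For sufficiently small $\lambda$, the two continuations of the pressure to the negative axis satisfy
$$\Im p\bigl(h\e{\mp\ii\pi}\bigr)\sim\pm\frac{m^*h}{2\pi}\exp\Bigl(-\frac{\pi\tau^2}{2m^*h}\Bigr)\qquad(h\searrow0).$$
\end{theorem}

\noindent The temperature and the corner energy enter only through $m^*$ and $\tau$. This is the universality predicted in~\cite{Vo}.

\begin{remark}
In~\cite{EJU} the weights are assumed to be analytic in a half-plane. Here such analyticity is a consequence of scale covariance. Applied at $h=0$, Section~\ref{sec:cutoff} shows that the density $-N'(A)$ is holomorphic in a sector larger than the right half-plane.
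\end{remark}

\begin{remark}
Dilations are essential to the proof, and we make no claim about lattice models. The results concern equilibrium. We do not address the interpretation of $\Im p$ as the decay rate of a dynamics.
\end{remark}

\subsection{Application to the Taylor series}

\begin{corollary}
For sufficiently small $\lambda$, the series $\sum_kp_kh^k$ is Borel summable to $p(h)$ for small $h>0$, and
$$p_k\sim(-1)^k\,\frac{m^*}{2\pi^2}\,(k-2)!\,\Bigl(\frac{2m^*}{\pi\tau^2}\Bigr)^{k-1}\qquad(k\to\infty).$$
\end{corollary}

\begin{proof}
By Watson's theorem~\cite{So}, the remainder bound of Theorem~\ref{thm:cont} in a sector of opening larger than $\pi$ implies Borel summability. Cauchy's formula in the slit disc of radius $h_1<h_0$ shows that
$$p(h)-\frac1\pi\int_0^{h_1}\frac{\Im p(t\e{-\ii\pi})}{t+h}\,\dd t$$
is holomorphic in $|h|<h_1$. Hence $p_k=\frac{(-1)^k}\pi\int_0^{h_1}\Im p(t\e{-\ii\pi})\,t^{-k-1}\dd t+O(C^k)$. The integral concentrates at $t$ of order $1/k$, and Theorem~\ref{thm:langer} turns it into a Gamma integral.
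\end{proof}

\section{Proof strategy}\label{sec:strategy}

\textbf{Step 1: Complex dilation.} Changing the unit of length by a factor $s$ replaces $\e{-|\gamma|}$ by $s^{n(\gamma)}\e{-s|\gamma|}$, the field by $s^2h$, and the pressure by $s^2p$. The contour expansion converges when $\Re s$ and $\Re(s^2h)$ are safely positive. Complex values of $s$ therefore continue $p$ up to $|\arg h|$ close to $3\pi/2$.

\medskip
\textbf{Step 2: Complex cutoff.} At field $-h$, let $Q(A)$ be the pressure of the system in which contours of area larger than $A$ are forbidden. Dilation multiplies $A$ by $s^2$, so $Q$ is holomorphic in $A$. As $A$ moves into the left half-plane, above or below the origin, the cutoff becomes irrelevant and $Q$ approaches one of the two continuations of $p$. Up to negligible terms,
$$p(h\e{-\ii\pi})-p(h\e{\ii\pi})=\int Q'(A)\,\dd A$$
along an arc of the circle $|A|=A_c$. This plays the role of the Bromwich integral in~\cite{EJU}.

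\medskip
\textbf{Step 3: Independent pieces.} For real $A$, the derivative $Q'(A)$ is expressed by the weight of one contour of area $A$ at coexistence. Such a contour contains many edges of logarithmic length, and these screen the interaction. We cut it into pieces that are independent and rotation invariant, with a total relative error $o(1)$.

\medskip
\textbf{Step 4: Area of a closed walk.} For a rotation invariant walk, the weight of loops of area at least $A$ is asymptotic to a Green function at distance $\sqrt{4\pi A}$. The relevant Green function has a logarithmic singularity in Fourier space, whose amplitude does not depend on the walk. This is the origin of the universal constant.

\medskip
\textbf{Step 5: Gaussian approximation.} Absolute values suffice to confine the integral of Step~2 to a window of width $R^{3/2}$ around $A_c$. In this window $Q'$ forms a normal family after rescaling, so its behaviour on the real axis determines the integral.

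\section{Analytic continuation. Cluster expansion and complex cutoff}\label{sec:cont}

Fix $\varphi_0\in(2\pi/5,\pi/2)$ with $3\varphi_0>\vartheta$, and set $c_0=\cos\varphi_0$ and $\kappa=c_0/32$. Throughout, $\delta>0$ is a sufficiently small constant and $\lambda\le\delta$ is sufficiently small depending on $\delta$ and $\varphi_0$. In the expressions $C\delta$ and $C\sqrt\delta$ the constant $C$ is absolute. Elsewhere $C$ and $c>0$ may depend on the fixed parameters. The Dirac mass at $0\in\R^2$ is $\delta_0$.

\subsection{Cluster expansion}

Orient a contour and root it at a vertex. In terms of its edges $\ell_i\e{\ii\phi_i}$, the measure $\Theta_0$ is at most $\delta_0(\sum_i\ell_i\e{\ii\phi_i})\prod_i\omega(\theta_i)\dd\ell_i\dd\phi_i$. Integrating $\delta_0$ against $\ell_1$ and $\ell_n$ cancels the sine at the root. Therefore
\be\label{eq:open}
 \Theta_0(\dd\gamma)\le\lambda\,\dd\phi_1\prod_{i=1}^{n-1}\omega(\theta_i)\dd\theta_i\prod_{i=2}^{n-1}\dd\ell_i .
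\ee
In particular, for each fixed $\varepsilon>0$,
\be\label{eq:peierls}
 \int2^{n(\gamma)}\e{-\varepsilon|\gamma|}\,\Theta_0(\dd\gamma)=O(\lambda^3)\qquad(\lambda\to0).
\ee

Let $\Xi_\Lambda(\zeta)$ be the partition function of disjoint contours in $\Lambda$ with activity $\zeta(\gamma)\Theta(\dd\gamma)$. We use \cite[Theorems 1 and 2]{Ue}, which say the following. Suppose that $\int_{\gamma'\cap\gamma\neq\emptyset}|\zeta(\gamma')|\e{b(\gamma')}\Theta(\dd\gamma')\le b(\gamma)$ for all $\gamma$, and that $|\zeta|\e{b}$ is integrable in $\Lambda$. Then $\log\Xi_\Lambda=\int_{\cC\subset\Lambda}\Phi(\dd\cC)$, an absolutely convergent sum over clusters $\cC$, that is, finite families of contours with connected union. The clusters with a distinguished member $\gamma$ contribute $\zeta(\gamma)\Theta(\dd\gamma)\,\Xi_{\Lambda\setminus\gamma}/\Xi_\Lambda$, and at most $|\zeta(\gamma)|\e{b(\gamma)}\Theta(\dd\gamma)$ in total variation.

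Call a translation invariant activity \emph{stable} if $|\zeta(\gamma)|\le2^{n(\gamma)+1}\e{-4\kappa|\gamma|}$. Two polygonal sets $\Gamma,\Gamma'$ intersect for a set of relative translations of area at most $|\Gamma||\Gamma'|$. By~\eqref{eq:peierls}, the criterion thus holds for $|\zeta(\gamma)|\e{2\kappa|\gamma|}$ with $b(\gamma)=\kappa|\gamma|$. Writing $|\cC|$ for the total length of a cluster, we obtain for stable activities
\be\label{eq:cluster}
 \int(1+|\cC|)\e{\kappa|\cC|}\,|\Phi_0|(\dd\cC)\le\delta,\qquad \int_{\cC\cap\Gamma\ne\emptyset}\e{\kappa|\cC|}\,|\Phi|(\dd\cC)\le\delta|\Gamma|.
\ee
Let $u_\Lambda(\cC)$ be the fraction of the length of $\cC$ that lies in $\Lambda$. For polygonal $\Lambda$,
\be\label{eq:surface}
 \log\Xi_\Lambda=|\Lambda|\int\Phi_0(\dd\cC)-\int_{\cC\cap\partial\Lambda\ne\emptyset}u_\Lambda(\cC)\,\Phi(\dd\cC),
\ee
and the last term is at most $\delta|\partial\Lambda|$ in modulus. Linear interpolation between two stable activities gives
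\be\label{eq:lip}
 |\log\Xi_\Lambda(\zeta)-\log\Xi_\Lambda(\zeta')|\le|\Lambda|\int|\zeta-\zeta'|\,\e{\kappa|\gamma|}\,\Theta_0(\dd\gamma).
\ee

\subsection{Stability}

Let $\cS=\{\frac12<|s|<2,\ |\arg s|<\varphi_0\}$. For $s\in\cS$, $\xi\in\mathbb C$ and $a\in(0,\infty]$, define $Z_\Lambda(s,\xi,a)$ by~\eqref{eq:Z} with field $\xi$ and with $\e{-|\gamma|}$ replaced by $s^{n(\gamma)}\e{-s|\gamma|}\mathbf 1_{A(\gamma)\le a}$. Put
$$\zeta_\xi(\gamma)=s^{n(\gamma)}\e{-s|\gamma|}\,\frac{Z_{\Int\gamma}(s,-\xi,\infty)}{Z_{\Int\gamma}(s,\xi,\infty)}\,\mathbf 1_{A(\gamma)\le a}.$$
Suppose that $\zeta_\xi$ is well defined and stable, and that $\Lambda$ contains the interior of each of its contours of area at most $a$. Iterating the decomposition with respect to outermost contours gives
\be\label{eq:PS}
 Z_\Lambda(s,\xi,a)=\e{\xi|\Lambda|}\,\Xi_\Lambda(\zeta_\xi).
\ee
Indeed, the remainder after $j$ iterations involves at least $j$ contours and is $O(C_\Lambda^j/j!)$. We denote the cluster measure by $\Phi^{s,\xi,a}$ and the pressure by $P(s,\xi,a)=\xi+\int\Phi_0^{s,\xi,a}(\dd\cC)$.

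\begin{lemma}\label{lem:stable}
There is $\xi_0>0$ such that the following holds for $s\in\cS$.
\begin{enumerate}
\item[(I)] If $(2|\Re\xi|+4\delta|\xi|)\sqrt{a/4\pi}<\frac34\Re s$, then $\zeta_\xi$ and $\zeta_{-\xi}$ are well defined and stable, and $|P(s,\xi,a)-P(s,-\xi,a)-2\xi|\le4\delta|\xi|$.
\item[(II)] If $0<|\xi|<\xi_0$ and $|\arg\xi|<\varphi_0$, then $\zeta_\xi$ is well defined for all $a\le\infty$, and $|\zeta_\xi(\gamma)|\le|s|^{n(\gamma)}\e{-(\Re s-3\delta)|\gamma|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to treat $a<\infty$. We first explain why stability may be assumed. Multiply the weight of each contour by $\varrho\in[0,1]$. Uniformly over $A(\gamma)\le a$, the functions $Z_{\Int\gamma}$ are bounded and Lipschitz in $\varrho$. Wherever~\eqref{eq:PS} holds with a stable activity, they are also bounded away from zero. We show below that stability implies that the ratio in the definition of the activity is at most $\e{(\Re s-4\kappa)|\gamma|}$. Twice this bound, and hence stability, then persists when $\varrho$ increases by a fixed step. The bound is clear at $\varrho=0$, so we reach $\varrho=1$. We suppress $\varrho$ from now on.

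(I) Let $Y=\sup_\Lambda|\Lambda|^{-1}|\log\Xi_\Lambda(\zeta_\xi)-\log\Xi_\Lambda(\zeta_{-\xi})|$, which is finite. The ratios in $\zeta_{\pm\xi}$ are $\e{\pm y}$ with $|y+2\xi A(\gamma)|\le YA(\gamma)$. Hence $|\zeta_\xi-\zeta_{-\xi}|\le2(2|\xi|+Y)A(\gamma)\max|\zeta_{\pm\xi}|$. By~\eqref{eq:lip} and~\eqref{eq:peierls}, $Y\le\delta(2|\xi|+Y)$, so $Y\le4\delta|\xi|$. The isoperimetric inequality gives $A(\gamma)\le|\gamma|\sqrt{a/4\pi}$. Therefore $|\Re y|\le\frac34|\gamma|\Re s\le(\Re s-4\kappa)|\gamma|$.

(II) Define $a_0$ by $3|\xi|\sqrt{a_0/4\pi}=c_0/4$, so that (I) applies with cutoff $a_0$. We may assume $a>a_0$. Call a contour large if its area exceeds $a_0$. Put $P_+=P(s,\xi,a)$ and $P_-=P(s,-\xi,a_0)$. By (I) and~\eqref{eq:cluster},
$$g:=\Re(P_+-P_-)\ge2c_0|\xi|-4\delta|\xi|-\e{-c/|\xi|}\ge c_0|\xi|.$$
Let $\Lambda=\Int\gamma$. Decompose $Z_\Lambda(s,-\xi,\infty)$ according to its outermost large contours $\gamma_i$, and let $E\subset\Lambda$ be the region outside them. A small contour cannot surround a large one, so~\eqref{eq:PS} applies in $E$ with cutoff $a_0$. By~\eqref{eq:surface},
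$$|Z_\Lambda(s,-\xi,\infty)|\le\e{|\Lambda|\Re P_++\delta|\gamma|}\int\e{-g|E|}\prod_i|s|^{n(\gamma_i)}\e{-(\Re s-2\delta)|\gamma_i|},$$
where the integral is over families of mutually external large contours. The activity $\tilde\zeta(\gamma')=|s|^{n(\gamma')}\e{-(\Re s-3\delta)|\gamma'|}\mathbf 1_{A(\gamma')>a_0}$ is stable, with pressure $\tilde g\le\e{-c/|\xi|}\le g$. Consequently
$$\e{-g|E|}\le\e{-\tilde g|\Lambda|}\prod_i\e{\delta|\gamma_i|}\,\Xi_{\Int\gamma_i}(\tilde\zeta),$$
and the integral is at most $\e{-\tilde g|\Lambda|}\Xi_\Lambda(\tilde\zeta)\le\e{\delta|\gamma|}$. Since $|Z_\Lambda(s,\xi,\infty)|\ge\e{|\Lambda|\Re P_+-\delta|\gamma|}$, the ratio is at most $\e{3\delta|\gamma|}$.
\end{proof}

For fixed $a$, the pressure $P$ is holomorphic in $(s,\xi)$ in both regions. Dilating an $n$-gon by $r>0$ multiplies $\Theta$ by $r^n$, so
\be\label{eq:scaling}
 P(rs,r^2\xi,a)=r^2P(s,\xi,r^2a).
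\ee

\begin{lemma}\label{lem:taylor}
There are translation invariant cluster measures $\Phi^{s,[k]}$, holomorphic in $s\in\cS$ and with exponential tails in $|\cC|$, such that in cases \textup{(I)} and \textup{(II)}, for all $n\ge1$,
$$\int(1+|\cC|)\,\Bigl|\Phi_0^{s,\xi,a}-\sum_{k<n}\xi^k\Phi_0^{s,[k]}\Bigr|(\dd\cC)\le C^nn!\,|\xi|^n+C\e{-\kappa\sqrt a}.$$
\end{lemma}

\begin{proof}
Consider the clusters with $j-1\le|\cC|<j$. Their contours have area less than $j^2/4\pi$. By (I), their weights without cutoff are holomorphic in $|\xi|\le c_0/j$, with weighted total variation at most $\delta\e{-\kappa(j-1)}$. Define $\Phi^{s,[k]}$ by the Taylor coefficients. The remainder of order $n$ is at most $(n+2)\delta\e{-\kappa(j-1)}(2j|\xi|/c_0)^n$. For $2j|\xi|\le c_0$ this is Cauchy's estimate. Otherwise it follows by bounding each term separately, with Cauchy's estimate for the coefficients and~\eqref{eq:cluster} for $\Phi^{s,\xi,a}$. The cutoff matters only for $j^2>4\pi a$, where it adds at most $\delta\e{-\kappa(j-1)}$. Sum over $j$.
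\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
For $0<|h|<\xi_0/4$ and $|\arg h|<3\varphi_0$, set
\be\label{eq:defp}
 p(h)=s^{-2}P(s,s^2h,\infty),\qquad s\in\cS,\quad|\arg h+2\arg s|<\varphi_0 .
\ee
The admissible $s$ form a nonempty connected open set. The right side is holomorphic in $s$ and, by~\eqref{eq:scaling}, constant along rays. It is therefore independent of $s$. It is holomorphic in $h$, and for $h>0$ the choice $s=1$ shows that it is the pressure. By Lemma~\ref{lem:taylor}, $P(s,\xi,\infty)$ has an expansion $\sum_kp_k(s)\xi^k$ with holomorphic coefficients, and~\eqref{eq:scaling} forces $p_k(s)=s^{2-2k}p_k(1)$. The remainder bound follows on taking $s=\e{-\ii\arg h/3}$.
\end{proof}

Note that $p_1(s)=m^*$, and that $|m^*-1|\le2\delta$ by Lemma~\ref{lem:stable}(I).

\subsection{The complex cutoff}\label{sec:cutoff}

For $h\ge0$ define
\be\label{eq:Q}
 Q(s^2a)=s^{-2}P(s,-s^2h,a)
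\ee
whenever $(s,-s^2h,a)$ satisfies (I). By~\eqref{eq:scaling} the right side depends only on $s^2a$. Varying $s$ at fixed $a$ shows that $Q$ is holomorphic.

The area has no atoms under $\Theta_0$, so almost every cluster has a unique contour of largest area. Summing over the other contours of the cluster, we get in both cases (I) and (II)
\be\label{eq:largest}
\begin{gathered}
 P(s,\xi,a)-P(s,\xi,a')=\int_{a'<A(\gamma)\le a}W(\gamma)\,\Theta_0(\dd\gamma),\\
 W(\gamma)=\zeta_\xi(\gamma)\exp\Bigl(-\int_{\cC\cap\gamma\ne\emptyset}\Phi^{s,\xi,A(\gamma)}(\dd\cC)\Bigr).
\end{gathered}
\ee
In case (I) we may apply~\eqref{eq:surface} to both partition functions in $\zeta_\xi$. With $A=A(\gamma)$ and $u=u_{\Int\gamma}$,
\be\label{eq:W}
\begin{split}
 W(\gamma)=s^{n(\gamma)}\exp\Bigl(&-s|\gamma|+A\bigl[P(s,-\xi,A)-P(s,\xi,A)\bigr]\\
 &-\int_{\cC\cap\gamma\ne\emptyset}\bigl[(1-u)\Phi^{s,\xi,A}+u\,\Phi^{s,-\xi,A}\bigr](\dd\cC)\Bigr).
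\end{split}
\ee
To first order in $\xi$, the second line is $U_s(\gamma)-\xi V_s(\gamma)$, where
\be\label{eq:UV}
 U_s(\gamma)=-\int_{\cC\cap\gamma\ne\emptyset}\Phi^{s,[0]}(\dd\cC),\qquad V_s(\gamma)=\int_{\cC\cap\gamma\ne\emptyset}(1-2u)\,\Phi^{s,[1]}(\dd\cC).
\ee

\section{Large contours at coexistence}\label{sec:drop}

In this section $s=1$ and $\xi=0$. We write $U=U_1$, $V=V_1$ and $w(\gamma)=\e{-|\gamma|+U(\gamma)}$. The intensity of contours in the plus state is $w\Theta_0$, so $N(A)=\int_{A(\gamma)\ge A}w\,\dd\Theta_0$. Along with Theorem~\ref{thm:drop} we prove the following.

\begin{prop}\label{prop:V}
We have $|\tau-1|\le6\delta$. For every $\varepsilon>0$, the contours with $A(\gamma)\ge A$ and $|V(\gamma)|>\varepsilon\sqrt A$ contribute $o(N(A))$ to $N(A)$.
\end{prop}

The definition of $U$ makes sense for every polygonal set $\Gamma$. Here~\eqref{eq:cluster} holds with $\kappa=1/4$, and $\diam\cC\le|\cC|/2$. Hence
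\be\label{eq:local}
 |U(\Gamma\cup\Gamma')-U(\Gamma)|\le\delta|\Gamma'|,\qquad\int_{\cC\cap\Gamma\ne\emptyset,\ \diam\cC\ge D}|\Phi|(\dd\cC)\le\delta|\Gamma|\e{-D/2}.
\ee
We let $R\to\infty$ and use the scales
$$L=K\log R,\qquad T=R^{1/100},\qquad A=\pi r^2R^2\ \text{ with }\ 0.9\le r\le1.1 .$$
The absolute constant $K\ge100$ is fixed in Lemma~\ref{lem:wild}, and $\delta$ is small depending on $K$. All estimates hold for large $R$, uniformly in $r$.

\subsection{Paths and pieces}

Let $\Omega_t$ be the set of polygonal paths of length $t$, up to translations and rotations. A path is given by the arc-length positions $t_i$ and turning angles $\theta_i$ of its vertices. We use the measure $\dd\gamma=\prod_i\omega(\theta_i)\dd t_i\dd\theta_i$. It has mass at most $\e{4\lambda t}$, and concatenation identifies $\Omega_t\times\Omega_{t'}$ with $\Omega_{t+t'}$. We write $X(\gamma)$ for the vector joining the endpoints. We set $w(\gamma)=\e{-t+U(\gamma)}$ for simple paths and $w(\gamma)=0$ otherwise.

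An arc is \emph{bad} if its length $D$ lies in $[L,R/100]$ and $|X|\le0.99D$. A path or closed polygon without bad arcs is \emph{tame}. An oriented closed polygon is \emph{short} if its signed area is at least $A$ and its length $\ell$ is at most $(1+10^{-4})\sqrt{4\pi A}$; then $\ell<7R$. Contours are oriented counterclockwise. On a short polygon,
\be\label{eq:chord}
 \text{points at arc distance $D\ge R/100$ are at distance at least $D/4$.}
\ee
Otherwise the chord between them splits the polygon into two closed curves. The isoperimetric inequality for signed areas then gives $4\pi A\le(\ell-\frac34D)^2+(\frac54D)^2\le\ell^2-\frac7{16}\ell D\le(1-\frac1{1600})\ell^2$, a contradiction.

A \emph{jog} is an edge with the following properties. Its length is in $[1,2]$. Its two neighbours have length at least $L$, and their directions differ by an angle $\psi\in[-\frac\pi6,\frac\pi6]$. The turning angle into the edge satisfies $\frac\pi3\le|\theta|\le\frac{2\pi}3$. Let $Y$ be its vector, in the frame of the preceding edge. Let $\Gamma_\pm$ be the adjacent segments of length $L$, and let $\Gamma$ be their union with the jog. Put $I=U(\Gamma)-U(\Gamma_-)-U(\Gamma_+)$. By~\eqref{eq:local}, applied to unit segments of $\Gamma_-$, we have $|I|\le C\delta$. The local weight of the jog, with respect to $\dd Y\dd\psi$, is
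$$j(Y,\psi)=\omega(\theta)\,\omega(\psi-\theta)\,|Y|^{-1}\e{-|Y|+I}\ge\lambda^2/400.$$
Fix a nonzero smooth function $0\le\chi(Y)\le\lambda^2/800$, supported on the allowed vectors and invariant under $\theta\mapsto-\theta$. \emph{Mark} each jog independently with probability $\chi(Y)/j(Y,\psi)\le\frac12$. Let $w^\circ(\gamma)$ be $w(\gamma)$ times the probability that no jog of $\gamma$ is marked. Cutting a path can only remove jogs.

A \emph{core} is a tame path of length at most $T$ whose first and last edges have length at least $L$; the two may coincide. A \emph{piece} is a core with initial direction $\phi\in[0,2\pi)$, followed by an edge $Y$. Pieces and closed polygons made of pieces carry the measures
$$\nu=w^\circ(\gamma)\,\dd t\,\dd\gamma\,\dd\phi\,\chi(Y)\dd Y,\qquad \cM=\sum_{n\ge1}\frac1n\,\delta_0(X_1+\dots+X_n)\,\nu^{\otimes n}.$$
The measure $\nu$ is invariant under rotations and reflections.

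\begin{lemma}\label{lem:factor}
Delete the marked jogs from a tame simple path of length at most $R/100$. Its weight, including the probability of the marking, is $1+o(1)$ times the product of the weights $w^\circ$ of the remaining parts and of a factor $\chi(Y)\dd Y\dd\psi$ for each mark. The same holds for tame short contours whose parts have length at most $T$. These marked contours are exactly the tame short polygons charged by $\cM$.
\end{lemma}

\begin{proof}
We must show that $U(\gamma)-\sum U(\text{part})-\sum I=o(1)$. By tameness and~\eqref{eq:chord}, a cluster of diameter less than $L/4$ meets $\gamma$ within an arc of length less than $L$. Such an arc lies in one part or in one set $\Gamma$, and it meets at most one marked jog. In both cases the cluster cancels from the difference. The other clusters contribute $O(R^2\e{-L/8})$ by~\eqref{eq:local}.

Conversely, consider a tame short polygon made of pieces. Tameness forces $|\psi|\le\pi/6$ at each junction, so the terminal edges of the pieces are jogs. Each set $\Gamma$ is simple, because its two turns have opposite signs. Hence the polygon is simple.
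\end{proof}

Let $e$ be a unit vector and define $\tau_R>0$ by
\be\label{eq:tauR}
 \int\e{\tau_R\,e\cdot X}\,\dd\nu=1 .
\ee
The left side is increasing in $\tau_R$. Since cores have length at least $L$, we have $\int\e{(1-6\delta)\,\mathrm{length}}\dd\nu\to0$. Straight cores of length about $L$ show that $\int\e{(1+2\delta)e\cdot X}\dd\nu\to\infty$. Thus $\tau_R$ exists and $|\tau_R-1|\le6\delta$. We also record that
\be\label{eq:long}
 (w\Theta_0)(\text{length}\ge\ell)+\cM(\text{length}\ge\ell)\le C\e{-(1-6\delta)\ell}.
\ee
For $w\Theta_0$ this follows from~\eqref{eq:peierls}. For $\cM$, integrate $\delta_0$ against one factor $\chi$. Until the end of Section~\ref{sec:conclusion} we write $\tau$ for $\tau_R$.

\subsection{Bounds for open paths}

The first lemma says that marks are frequent.

\begin{lemma}\label{lem:unmarked}
Let $z(t)=\int_{\Omega_t,\,\mathrm{tame}}w^\circ\e{\tau|X|}\dd\gamma$. Then $z(t)\le R\,\e{-t/\sqrt T}$ for $t\le R/100$.
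\end{lemma}

\begin{proof}
Put $M=R^{1/10000}$. By tameness and~\eqref{eq:local}, cutting a path in two changes $U$ by at most $C\delta L$. Hence
\be\label{eq:submult}
 z(t+t')\le Mz(t)z(t')\qquad(t+t'\le R/100).
\ee
We claim that
\be\label{eq:zint}
 \int_0^{T/2}\frac{z(t)}{\sqrt{1+t}}\,\dd t\le C\int_0^{T/2}\dd t\int\dd\phi\int_{\mathrm{tame}}w^\circ\e{\tau e\cdot X}\dd\gamma\le M .
\ee
The first inequality comes from the integral over the initial direction $\phi$. For the second, let $E(y)=(1-\sqrt\delta)y-e\cdot\gamma(y)$. Choose a maximum point $y_1$ of $E$ on $[0,t]$ and a minimum point $y_2$ on $[y_1,t]$, both at vertices or endpoints. Cut the path there and drop the factors $\omega\le1$ at the cuts. Each outer part, of length $y$ say, has $e\cdot X\le(1-\sqrt\delta)y$. It contributes at most $1+2\pi\int_0^\infty\e{(C\delta-\tau\sqrt\delta)y}\dd y\le C$.

Every initial or final arc of the middle part has $e\cdot X\ge(1-\sqrt\delta)\times\text{length}$. Prolong the first and the last edge of the middle part by $L$. The same inequality holds for every arc that meets a prolongation. So the new path is simple and tame, and it is a core. The prolongation is injective and preserves the measure. It creates at most two jogs, and it lowers $w^\circ\e{\tau e\cdot X}$ by a factor of at most $4\e{C\sqrt\delta L}$. By~\eqref{eq:tauR}, the middle parts contribute at most a constant times $\e{C\sqrt\delta L}$. This proves~\eqref{eq:zint} for small $\delta$.

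By~\eqref{eq:zint} there is $t_0\in[M^6,2M^6]$ with $Mz(t_0)\le2/M$. Since $z$ is bounded on $[0,1]$, \eqref{eq:submult} and~\eqref{eq:zint} give $z(t)\le CM^5$ for $t\le t_0$. Hence $z(t)\le CM^5(2/M)^{\lfloor t/t_0\rfloor}$, and $t_0\ll\sqrt T$.
\end{proof}

Let $\fa(\gamma)$ be the signed area of a path closed by its chord. To keep track of areas we use
$$d(\gamma)=\inf\Bigl\{|\gamma'|+\frac4R\,|\fa(\gamma')-\fa(\gamma)|\ :\ \gamma'\text{ is a rectifiable path with the endpoints of }\gamma\Bigr\}.$$
This functional is rotation invariant and subadditive under concatenation. We have $d(\gamma)\le|\gamma|$. Since $|\fa(\gamma)|\le|\gamma|^2/2\pi$, also
\be\label{eq:dupper}
 d(\gamma)\le|X|+\frac{2|\gamma|^2}{\pi R};\qquad\text{in particular }d(\gamma)\le0.997|\gamma|\text{ for bad arcs}.
\ee
If a closed polygon of signed area at least $A$ is cut into arcs $\gamma_i$, then
\be\label{eq:dlower}
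 \textstyle\sum_id(\gamma_i)\ge\sqrt{4\pi A}.
\ee
Indeed, competitors $\gamma_i'$ form a closed curve of some signed area $A'$, and $\sqrt{4\pi A'_+}+\frac4R(A-A')_+\ge\sqrt{4\pi A}$.

\begin{lemma}\label{lem:chains}
There is an absolute constant $C_1$ with the following properties.
\begin{enumerate}
\item[(a)] The integral of $\e{\tau d}$ over chains of pieces of length at most $8R$, with respect to $\sum_n\nu^{\otimes n}$, is at most $R^{C_1}$.
\item[(b)] For $t\le R/100$ we have $\int_{\Omega_t,\,\mathrm{tame}}w\,\e{\tau d}\dd\gamma\le R^{C_1+4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By subadditivity it suffices to treat chains $\gamma$ of length at most $R/100$. Take coordinates in which the chord of $\gamma$ lies on the first axis and is centred at the origin. For $|b|\le4/R$ consider the unit vector field $\alpha(x)=(\sqrt{1-b^2x_1^2},\,bx_1)$. Its curl is $b$. The short circular arc $\gamma_b$ of curvature $b$ that joins the endpoints of $\gamma$ is an integral curve. By Stokes' theorem,
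$$\int_\gamma\alpha=|\gamma_b|+b\bigl(\fa(\gamma)-\fa(\gamma_b)\bigr).$$
Choose $b$ with $\fa(\gamma_b)=\fa(\gamma)$ if possible, and otherwise the nearer of the values $\pm4/R$. Then $d(\gamma)\le\int_\gamma\alpha$. Seen from the starting point of $\gamma$, these fields form a family with three parameters. Discretizing it gives at most $R^{10}$ fixed fields such that $d(\gamma)\le1+\max_\alpha\int_\gamma\alpha$ for all $\gamma$.

Fix such a field. For a piece starting at $x$, with $e=\alpha(x)$,
$$\int_{\rm piece}\alpha=e\cdot X+\tfrac12X\cdot(X\cdot\nabla)\alpha(x)+b\,\fa+O(T^3/R^2).$$
Take expectations under the probability measure $\e{\tau e\cdot X}\nu$. Reflection invariance gives $\mathbb E\fa=\mathbb EX_\parallel X_\perp=0$. The coefficient of $X_\parallel^2$ vanishes because $|\alpha|=1$. Rotation invariance and an integration by parts in the angle give $\tau\mathbb EX_\perp^2=\mathbb EX_\parallel$. The correction to $e\cdot X$ thus has mean at most $(C/R)\,\mathbb E[\text{length}]$, and it is $O(T^2/R)$ pointwise. Since $T^4\ll R$, there is a constant $C'$ with
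$$\int\exp\Bigl(\tau\int_{\rm piece}\alpha-\frac{C'}R\,\text{length}\Bigr)\dd\nu\le1 .$$
Iterate this bound, and sum over the fields and over $n\le R$.

(b) By~\eqref{eq:dupper} and Lemma~\ref{lem:unmarked}, the integral of $w^\circ\e{\tau d}$ over tame paths of a given length $t'\le T$ is at most $2R$. For $t'>T$, cut the path into arcs with lengths in $[T/2,T]$, as in~\eqref{eq:submult}. This gives the bound $\e{-t'/(4\sqrt T)}$. Now cut a path in $\Omega_t$ at its marks and apply Lemma~\ref{lem:factor}. Between the first and the last part we see chains of pieces, separated by parts longer than $T$. The total is at most $C(RT)^2R^{C_1}\sum_{k\ge0}(R^{C_1}\e{-\sqrt T/5})^k$.
\end{proof}

\subsection{Closed polygons}

\begin{lemma}\label{lem:wild}
If $K$ is a large enough absolute constant, each of the following has weight at most $R^{-2}\e{-\tau\sqrt{4\pi A}}$:
\begin{enumerate}
\item[(a)] short contours that are not tame, under $w\Theta_0$;
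\item[(b)] tame short contours with an unmarked arc of length $T$, under $w\Theta_0$ and the marking;
\item[(c)] short polygons that are not tame, under $\cM$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Select bad arcs with disjoint interiors greedily, longest first. Let $m\ge1$ be their number and $B\ge mL$ their total length. The arcs between them are tame. Every bad arc lies in the threefold enlargement of a selected one.

Open the contour at a vertex and prolong both ends by lengths that are uniform in $[0,1]$. By~\eqref{eq:open}, the image of $\Theta_0$ is at most $2\pi\lambda\,\dd t\,\dd\gamma$. Split the tame arcs at the root, shrink them to integer endpoints in $[0,t]$, and subdivide them. This gives at most $m+710$ tame arcs $G_i$, with integer endpoints and lengths at most $R/100$. The rest of $[0,t]$ has length $B'\in[B,B+2m+6]$. By~\eqref{eq:dupper} and~\eqref{eq:dlower},
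\be\label{eq:wild1}
 \textstyle\sum_id(G_i)+0.999B'\ge\sqrt{4\pi A}.
\ee
Remove from the $G_i$ the enlarged bad arcs and the points within arc distance $L$ of an endpoint. The removed length is at most an absolute constant times $B$. What remains of different $G_i$ is at distance at least $L/4$, by~\eqref{eq:chord} and because no bad arc meets it. So~\eqref{eq:local} gives
\be\label{eq:wild2}
 w(\gamma)\le C\e{-(1-C\delta)B'}\textstyle\prod_iw(G_i).
\ee
Fix $t$ and the parameter intervals of the $G_i$. Combine \eqref{eq:wild1} with~\eqref{eq:wild2} and integrate over $\Omega_t$, using its product structure and Lemma~\ref{lem:chains}(b). The result is at most
$$C\e{-\tau\sqrt{4\pi A}}\,R^{(C_1+4)(m+710)}\,\e{-mL/2000}.$$
There are at most $R^{3(m+710)}$ choices of intervals, and $t\le8R$. For large $K$ the sum over $m\ge1$ is as small as claimed.

(b) Argue in the same way with $m=0$, choosing one of the $G_i$ to be unmarked and of length in $[T/3,T]$. The cuts cost a factor $\e{C\delta L}$. By Lemma~\ref{lem:unmarked}, the unmarked arc contributes at most $2R\e{-\sqrt T/3}$, which beats every power of $R$.

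(c) Take one bad arc and number the pieces so that those meeting it come first. Integrate $\delta_0$ against the factor $\chi$ of the very last piece. The first group of pieces, without its terminal edge, can be written as $\gamma_-\gamma_0\gamma_+$. Here $\gamma_-$ is an initial arc of the first core, $\gamma_+$ is a final arc of the last core of the group, both have integer lengths, and $\gamma_0$ differs from the bad arc by at most $3$ at either end. If the group is a single piece, then $\gamma_+$ is empty, because cores are tame.

We have $d(\gamma_0)\le0.998|\gamma_0|$. By~\eqref{eq:local}, the paths $\gamma_0$ of length $D$, with their marked edges, contribute a weight of at most $\e{-(1-C\delta)D}$, while $\gamma_\pm$ keep their weights $w^\circ$. Lemma~\ref{lem:unmarked} controls $\gamma_\pm$ and the very last core. Lemma~\ref{lem:chains}(a) controls the other pieces. By~\eqref{eq:dlower}, the total is at most
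$$C\e{-\tau\sqrt{4\pi A}}\,R^{C_1}(RT)^3\int_{L-6}^\infty\e{-D/1000}\dd D.\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{thm:drop} and Proposition~\ref{prop:V}}\label{sec:conclusion}

Let $N_*(y)=\sqrt{\tau/2\pi}\,(4\pi y)^{-3/4}\e{-\tau\sqrt{4\pi y}}$. Polygons of area at least $A$ that are not short are negligible by~\eqref{eq:long}. Lemmas~\ref{lem:factor} and~\ref{lem:wild} therefore give
\be\label{eq:NM}
 N(A)=(1+o(1))\,\cM(\text{area}\ge A)+o(N_*(A)).
\ee
The area equals $\mathcal A+\sum_i\fa_i$, where $\mathcal A$ is the signed area of the polygon with edges $X_1,\dots,X_n$. The following statement about random walks is proven in the appendix.

\begin{prop}\label{prop:walk}
Uniformly for $\pi R^2/4\le y\le4\pi R^2$, we have $\cM(\mathcal A\ge y)\sim N_*(y)$.
\end{prop}

By~\eqref{eq:long} we may restrict $\cM$ to polygons of length at most $8R$. Then $|\sum\fa_i|\le CRT$. Reflecting one piece in its chord preserves $\cM$, the length and $\mathcal A$, and changes the sign of $\fa_i$. Condition on the pieces up to these reflections. By Hoeffding's inequality, $|\sum\fa_i|\ge x$ has conditional probability at most $2\e{-cx^2/(RT^4)}$. On the other hand $N_*(A-x)\le C\e{Cx/R}N_*(A)$ for $x\le CRT$, and $N_*(A\pm R^{0.9})\sim N_*(A)$. So the polygons with area at least $A$ and $|\sum\fa_i|\ge R^{0.9}$ have weight $o(N_*(A))$, and $N(A)\sim N_*(A)$.

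Next consider $V$ on a tame short polygon made of pieces. There are at most $7R/L$ marks. The clusters that meet the polygon within arc distance $4\diam\cC+10$ of a given mark contribute $O(1)$ to~\eqref{eq:UV}, because $\Phi^{1,[1]}$ has exponential tails. A cluster that meets a core at arc distance more than $4\diam\cC+8$ from both its ends meets nothing else of the polygon. For such a cluster, $u$ is the fraction of its length that lies to the left of the core. Hence $V=\sum_iV_i+O(R/L)$, where $V_i$ depends only on the $i$-th core, is $O(T)$, and is odd under reflection. By Hoeffding's inequality, $|\sum V_i|>R^{0.9}$ has conditional probability $o(1)$. Since we may assume $\mathcal A\ge A-R^{0.9}$, the claim on $V$ follows.

It remains to remove the dependence of $\tau_R$ on $R$. For $R\le R'\le1.1R$, both $\tau_R$ and $\tau_{R'}$ give the asymptotics of $N(\pi R'^2)$. Thus $\tau_R-\tau_{R'}=o(1/R)$ uniformly. Summing along geometric sequences shows that $\tau_R=\tau+o(1/R)$ for a constant $\tau$, which may replace $\tau_R$ in $N_*$. \qed

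\section{Evaluation of the contour integral. Proof of Theorem~\ref{thm:langer}}\label{sec:eval}

Let $h\searrow0$, with $\Delta$, $R$, $A_c$ and $S$ as in~\eqref{eq:crit}. We write
$$A=A_c\,r^2\e{2\ii\varphi},\qquad s=\e{\ii\varphi},\qquad\xi=-s^2h.$$
For $a=|A|$, condition (I) reads $(|\cos2\varphi|+2\delta)\,r\tau/(2m^*)<\frac34\cos\varphi$. It holds for $r<1.2$ and $|\varphi|<\pi/3$, since $|\cos2\varphi|\le\cos\varphi$ there. So the function $Q$ of~\eqref{eq:Q} is holomorphic in this region.

\subsection{The jump as an integral}

Take $\varphi=\pm3\pi/10$. Then $s$ is admissible in~\eqref{eq:defp} for the field $h\e{\mp\ii\pi}$, because $\arg\xi=\mp2\pi/5$. Lemma~\ref{lem:stable}(II) gives $|W(\gamma)|\le\e{-(\cos(3\pi/10)-4\delta)|\gamma|}$, and $\cos(3\pi/10)>0.58$. Contours of area at least $A_c$ have length at least $2S/\tau$. By~\eqref{eq:largest} and~\eqref{eq:peierls},
$$p(h\e{\mp\ii\pi})=Q(A_c\e{\pm3\pi\ii/5})+O(\e{-1.1S}).$$
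The two values of $p$ are complex conjugates. Therefore
\be\label{eq:jump}
 2\ii\Im p(h\e{-\ii\pi})=\int Q'(A)\,\dd A+O(\e{-1.1S}),
\ee
where the integral runs counterclockwise along $r=1$, $|\varphi|\le3\pi/10$.

\subsection{Upper bound}

For contours with $A(\gamma)/A_c\in[0.8^2,1.2^2)$ and for $|\varphi|<\pi/3$, Lemma~\ref{lem:taylor} turns~\eqref{eq:W} into
\be\label{eq:Wexp}
 W(\gamma)=s^{n(\gamma)}\exp\Bigl(-s|\gamma|+U_s(\gamma)+s^2\Delta A(\gamma)+s^2hV_s(\gamma)+O(h+h^2|\gamma|)\Bigr).
\ee
Here $|V_s(\gamma)|\le C|\gamma|$. The function $U_s(\gamma)$ is holomorphic in $\cS$, bounded by $\delta|\gamma|$, and real for real $s$. Its real part is thus even in $\varphi$, and $\Re U_s\le U+C\delta\varphi^2|\gamma|$. It follows that
$$|W(\gamma)|\le Cw(\gamma)\exp\Bigl(\Delta A(\gamma)\cos2\varphi+\bigl(1.01(1-\cos\varphi)+Ch\bigr)|\gamma|\Bigr).$$

Let $|r-1|\le0.1$ and $|\varphi|\le3\pi/10$. We bound $|Q'(A)|$ by its average over the disc of radius $R$ around $A$. The argument varies by $O(1/R)$ on this disc. Along each ray, \eqref{eq:largest} bounds the integral of $|Q'|$ by that of $|W|$. Hence
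$$|Q'(A)|\le\frac CR\,\e{\Delta\Re A}\int_{A(\gamma)\ge|A|-R}w(\gamma)\,\e{(1.01(1-\cos\varphi)+C/R)|\gamma|}\,\Theta_0(\dd\gamma).$$
For contours with $|\gamma|\le1.1\cdot2\pi rR$ we use Theorem~\ref{thm:drop}. For longer contours, $w\le\e{-(1-\delta)|\gamma|}$ and~\eqref{eq:peierls} give a smaller bound. We obtain
\be\label{eq:Qbound}
 |Q'(A)|\le CR^{-5/2}\exp\Bigl(S\bigl[r^2\cos2\varphi-2r+2.4\,r(1-\cos\varphi)\bigr]\Bigr).
\ee
The bracket is $-1+O((r-1)^2+\varphi^2)$. On the arc $r=1$ it equals
$$-1-(1-\cos\varphi)(2\cos\varphi-0.4)\le-1-c\varphi^2.$$

\subsection{Gaussian approximation}

Put $A=A_c\e{z/\sqrt S}$ and
$$g_h(z)=\frac{2\pi}\Delta\,\e{S}\,Q'(A)\,\frac A{\sqrt S}.$$
By~\eqref{eq:Qbound}, the holomorphic functions $g_h$ are uniformly bounded on each compact subset of $\mathbb C$ as $h\searrow0$. Moreover $|g_h(\ii y)|\le C\e{-cy^2}$ along the arc in~\eqref{eq:jump}.

Fix a real $z$. By~\eqref{eq:largest}, $Q(A+R)-Q(A)$ is the integral of~\eqref{eq:Wexp}, with $s=1$, over $A<A(\gamma)\le A+R$. Contours longer than $8R$ are negligible by~\eqref{eq:long}. On the others $hV$ is bounded, and it tends to zero in measure by Proposition~\ref{prop:V}. Theorem~\ref{thm:drop} gives $N(A+yR)/N(A)\to\e{-\tau y}$, while $\Delta R=\tau$. Thus
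$$\frac{Q(A+R)-Q(A)}R\sim\Delta N(A)\e{\Delta A}\sim\Delta\sqrt{\frac\tau{2\pi}}\,(2\pi R)^{-3/2}\,\e{-S+z^2/4}.$$
In the variable $z$ the interval $[A,A+R]$ shrinks to a point, and the $g_h$ are equicontinuous. Since $A/\sqrt S\sim R^{3/2}\sqrt{\pi/\tau}$, we conclude that
$$g_h(z)\to\frac{\e{z^2/4}}{2\sqrt\pi}.$$
By Vitali's theorem this holds for all complex $z$. Dominated convergence gives
$$\int Q'(A)\,\dd A=\frac\Delta{2\pi}\,\e{-S}\int g_h(\ii y)\,\ii\,\dd y\sim\ii\,\frac\Delta{2\pi}\,\e{-S}.$$
Together with~\eqref{eq:jump}, this proves Theorem~\ref{thm:langer}. \qed

\appendix
\section{Proof of Proposition~\ref{prop:walk}}

Here $\tau=\tau_R$. Radial functions on $\R^2$ and their Fourier transforms are written as functions of the radius. We begin with a linear form of L\'evy's area formula.

\begin{lemma}\label{lem:levy}
Let $u$ be a radial Schwartz function on $\R^2$. For $y>0$ put
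$$N_u(y)=\sum_{k\ge1}(-1)^{k-1}u\bigl(\sqrt{4\pi ky}\bigr),\qquad N_u(-y)=u(0)-N_u(y).$$
The Fourier transform of the distribution $-N_u'$ is $\frac{|b|}{2\pi}\sum_{m\ge0}\hat u\bigl(\sqrt{|b|(2m+1)}\bigr)$.
\end{lemma}

\begin{proof}
For $u=\e{-|x|^2/2t}$ we have $N_u(y)=1/(1+\e{2\pi y/t})$, and both sides equal $(tb/2)/\sinh(tb/2)$. Both $N_u$ and the sum over $m$ depend continuously on $u$, with values in $L^\infty$; note that $|N_u|\le2\int_0^\infty|u'|$. The Gaussians span a dense subspace of the radial Schwartz functions, by the Hahn--Banach theorem and the injectivity of the Laplace transform.
\end{proof}

\subsection*{The characteristic function of the area}
Let $\nu(x)$ be the density of $X$ under $\nu$, and let $\hat\nu(p)=\int\e{\ii px_1}\nu(x)\dd x$. The density is radial and supported in $|x|\le T+2$. We have $\hat\nu(0)\le\frac12$ and $\hat\nu(\ii\tau)=1$. Integrating first over the edge $Y$, whose density $\chi$ is fixed and smooth, we find
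\be\label{eq:smooth}
 |\hat\nu(p)|\le\bigl(1-c\min\{1,(\Re p)^2\}\bigr)\,\hat\nu(\ii\Im p)\quad(|\Im p|\le2),\qquad\int|\partial^\beta\nu|\,\e{\tau|x|}\dd x\le C_\beta\sqrt T .
\ee
For the second bound, average~\eqref{eq:tauR} over $e$.

The factor $\e{\ii b\mathcal A}$ turns convolution into twisted convolution, with phase $\e{\ii b\,x\wedge x'/2}$. The Laguerre functions $\ell_m(x)=L_m(|b||x|^2/2)\e{-|b||x|^2/4}$ form an orthogonal basis of the radial functions in $L^2$, and the functions $\frac{|b|}{2\pi}\ell_m$ are mutually orthogonal idempotents for this product~\cite{Th}. Moreover $\ell_m(0)=1$ and $(-\nabla^2+\frac14b^2|x|^2)\ell_m=|b|(2m+1)\ell_m$.

For complex $p$ and $b$, let $\Psi$ be the regular radial solution of $(-\nabla^2+\frac14b^2|x|^2)\Psi=p^2\Psi$ with $\Psi(0)=1$. Then $\hat\nu(p,b)=\int\Psi\nu\,\dd x$ is entire and even in both variables, and $\hat\nu(p,0)=\hat\nu(p)$. Expanding $\nu$ in Laguerre functions gives, for real $b\neq0$,
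\be\label{eq:F}
 F(b):=\int\e{\ii b\mathcal A}\,\dd\cM=\frac{|b|}{2\pi}\sum_{m\ge0}f\bigl(\sqrt{|b|(2m+1)},b\bigr),\qquad f(p,b)=-\log\bigl(1-\hat\nu(p,b)\bigr).
\ee

\subsection*{The logarithmic singularity}
We work in the strip $|\Im p|\le\tau+T^{-8}$. As a function of the radius $x$, the quantity $G=(|\Psi'|^2+|p|^2|\Psi|^2)^{1/2}$ satisfies $G'\le(|\Im p|+|b|^2x^2/4|p|)G$, because the term $\Psi'/x$ in the equation is dissipative. Hence $|\Psi(x)|\le C\e{\tau x}$ for $x\le T+2$ and $|b|\le T^{-2}$. For $|p|\le\frac12$ use the maximum principle in $p$. Repeated integration by parts, \eqref{eq:smooth} and Cauchy's estimate in $b^2$ now give, for every $k$,
\be\label{eq:pert}
 |\hat\nu(p,b)|\le\frac{C_k\sqrt T}{(1+|p|)^k},\qquad|\hat\nu(p,b)-\hat\nu(p)|\le\frac{C_k|b|^2T^5}{(1+|p|)^k}.
\ee

The function $y\mapsto\hat\nu(\ii y)$ is convex, so $|\hat\nu'(\ii\tau)|\ge1/(2\tau)$. Near $\ii\tau$ we have $|\hat\nu'|\le CT$ and $|\hat\nu''|\le CT^2$. In the discs $|p\mp\ii\tau|\le T^{-3}$, the function $1-\hat\nu(p)$ therefore equals its linear part times $1+o(1)$. In the rest of the strip, \eqref{eq:smooth} and convexity give $|\hat\nu(p)|\le1-cT^{-6}$.

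Let $|b|\le b_0:=T^{-10}$. By~\eqref{eq:pert} and Rouch\'e's theorem, $1-\hat\nu(\cdot,b)$ has exactly two zeros $\pm\ii\tau_b$ in the strip, and $|\tau_b-\tau|\le C|b|^2T^5$. Thus
$$f(p,b)=-\log\frac{p^2+\tau_b^2}{p^2+4}+\tilde f(p,b),$$
where $\tilde f$ is even, holomorphic in the strip, and bounded by $T^C(1+|p|)^{-2}$. Let $u(x,b)$ be the inverse Fourier transform of $f(\cdot,b)$ on $\R^2$. The logarithm contributes $[\tau_bK_1(\tau_bx)-2K_1(2x)]/(\pi x)$, with $K_1$ the modified Bessel function. The remainder contributes $\frac1{4\pi}\int_{\R+\ii0}\tilde f(p,b)H_0^{(1)}(px)\,p\,\dd p$, and we shift this integral to the upper edge of the strip. The result is
\be\label{eq:u}
 u(x,b)=\sqrt{\frac{\tau_b}{2\pi}}\;x^{-3/2}\e{-\tau_bx}\bigl(1+O(1/x)\bigr)\qquad(x\ge R,\ |b|\le b_0).
\ee
In the smaller strip $|\Im p|\le\frac12$ we have $|\hat\nu(p,b)|\le0.8$. So by~\eqref{eq:pert} each Schwartz seminorm of $u(\cdot,b)$ is at most a power of $T$.

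\subsection*{Fourier inversion}
Write $u(x,b)=\sum_ju_j(x)b^{2j}$ and $N_j=N_{u_j}$. Let $g$ be the centred normal density with standard deviation $H=R^{0.9}$. Put $J=\lceil R^{1.1}\rceil$ and $\bar N(y)=\cM(\mathcal A\ge y)$. We insert~\eqref{eq:F} into
$$-(g'*\bar N)(y)=\frac1{2\pi}\int\e{-\ii by-H^2b^2/2}F(b)\,\dd b$$
and expand $f$ in its second argument. For $|b|\le b_0/2$, truncating after $J$ terms causes an error $T^C4^{-J}$. For $|b|>b_0/2$, the Gaussian factor suppresses both the bounded function $F$ and the truncated sum, because $H^2b_0^2=R^{1.6}\gg J$. Lemma~\ref{lem:levy} then yields
\be\label{eq:series}
 g'*\bar N=\sum_{j<J}(-1)^j\,g^{(2j+1)}*N_j+O\bigl(\e{-R^{1.1}}\bigr).
\ee

Let $y=\pi r^2R^2$ with $\frac14\le r\le4$. We use Cram\'er's bound for Hermite functions, $|g^{(k)}(y')|\le CH^{-1}(\sqrt k/H)^k\e{-y'^2/4H^2}$. Since $\|N_j\|_\infty\le T^Cb_0^{-2j}$ and $\sqrt J\ll Hb_0$, the points $y'$ with $|y'-y|>R^{3/2}$ contribute $O(\e{-R^{1.1}})$ to the sum in~\eqref{eq:series}. For the other points, \eqref{eq:u} gives $N_0(y')\sim N_*(y')$. For $j\ge1$ we apply Cauchy's estimate to~\eqref{eq:u} on the circle $|b|^2=\min\{j/(RT^5),b_0^2\}$, which gives $|N_j(y')|\le C^j|b|^{-2j}N_*(y')$. As $j/|b|^2\le2R^{1.3}$, we obtain
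$$|g^{(2j+1)}*N_j(y)|\le H^{-1}\bigl(CR^{-1/2}\bigr)^jN_*(y)\qquad(1\le j<J),$$
up to the negligible contribution just mentioned.

Integrate~\eqref{eq:series} from $y$ to $16\pi R^2$. For $r\le3$, the terms with $j\ge1$ contribute $O(R^{-0.4}N_*(y))$. The boundary term at $16\pi R^2$ is negligible, by~\eqref{eq:long} and the isoperimetric inequality. Since $H\ll R$, it follows that
$$g*\bar N(y)\sim g*N_0(y)\sim N_*(y)\qquad(\tfrac14\le r\le3).$$

Finally we remove the smoothing. Let $B=R^{0.95}$, so that $H\ll B\ll R$. Because $\bar N$ is decreasing, $\bar N(y+B)\le(1+o(1))\,g*\bar N(y)$. This proves $\bar N\le(1+o(1))N_*$ for $\frac13\le r\le3$. This bound and the boundedness of $\bar N$ show that, for $\frac12\le r\le2$, the points $y'<y$ contribute $o(N_*(y))$ to $g*\bar N(y+B)$. Hence $\bar N(y)\ge g*\bar N(y+B)-o(N_*(y))=(1-o(1))N_*(y)$. \qed

\end{document}
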